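\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Holomorphic vector fields without generalized separatrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\ge3$ we construct a holomorphic vector field with an isolated zero at the origin of $\C^n$ such that no
integral curve, however it is parametrized by a sector, tends to the origin exponentially fast. Hence the separatrix
theorem of Camacho and Sad fails in higher dimension even if complex powers and logarithms are allowed.
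\end{abstract}

\maketitle

Let $X$ be a holomorphic vector field with an isolated zero at the origin of $\C^n$, or of an analytic subvariety of
$\C^n$. A \emph{separatrix} of $X$ is an invariant germ of analytic curve through the origin. Separatrices always exist
in $\C^2$ \cite{CS}, and on normal surfaces whose resolution graph has no cycles \cite{Camacho}. On other singular
surfaces they may be missing, for foliations \cite{Camacho} and also for vector fields \cite{Guillot}. G\'omez-Mont and
Luengo \cite{GL} found vector fields without separatrices in $\C^3$, and Luengo and Olivares \cite{LO} extended their
construction to higher dimension.

These last results exclude analytic curves. A leaf can also reach the origin in the manner of
$t\mapsto(t^{\lambda_1},\dots,t^{\lambda_n})$, with arbitrary complex exponents and possibly with logarithms. Such leaves
appear at singularities of Poincar\'e type, in particular at those lying on corners of an exceptional divisor, and they
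are the ones produced by the classical method of quasihomogeneous truncation \cite{KF}. One is thus led to ask whether the
separatrix theorem holds in every dimension once these transcendental curves are admitted. A positive answer would supply
a substitute for the separatrix in arguments that rest on \cite{CS}, such as Rebelo's bound on the order of a semicomplete
vector field \cite{Rebelo}; see the survey \cite{RR}. A real version is true in dimension three: an isolated zero of a real
analytic vector field is the limit of some nonconstant trajectory \cite{Brunella}. As far as we know the complex question
has remained open. We answer it in the negative, for a very wide class of curves.

\begin{defn}\label{def}
A \emph{generalized separatrix} of $X$ is a bounded nonconstant holomorphic map $\gamma$ from a sector
$\{s\in\C:|s|>r,\ |\arg s|<\theta\}$ to the domain of $X$ which is tangent to $X$, that is
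$\gamma'\wedge X(\gamma)=0$, and satisfies
\[
|\gamma(s)|\le\exp(-s^{\delta})
\]
for some $\delta>0$ and all large real $s$.
\end{defn}

The opening of the sector may be as small as we like, $s$ need not be the time of $X$, and no asymptotic expansion is
required. The substitution $t=e^{-s}$ turns separatrices and all the curves mentioned above into generalized separatrices.

\begin{thm}\label{main}
For all $n\ge3$ and $k\ge1$ there is a germ of holomorphic vector field at $0\in\C^n$ which has an isolated zero of order
at least $k$ and has no generalized separatrix.
\end{thm}

The example is built first on a singular surface and then extended to the ambient space. For a germ $(V,0)$ we denote by
$\mm$ the maximal ideal of $\mathcal O_V$ and by $\Theta_V$ the module of germs of holomorphic vector fields on $V$. Given
a function $h$, we denote by $J$ the ideal generated by its partial derivatives.

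\begin{thm}\label{surface}
Let $h=x_1^4+x_2^4+x_3^4+x_1x_2x_3$ and $Y=\{h=0\}\subset(\C^3,0)$. For every $k\ge1$ there is a vector field in
$\mm^kJ\,\Theta_Y$ which has an isolated zero and has no generalized separatrix.
\end{thm}

\begin{thm}\label{extension}
Let $h:(\C^n,0)\to(\C,0)$, $n\ge3$, be a submersion outside the origin, and let $Y=\{h=0\}$. Suppose that
$Z\in\mm^kJ\,\Theta_Y$, $k\ge1$, has an isolated zero. Then $Z$ extends to a vector field on $(\C^n,0)$ with an isolated
zero of order at least $k$, all of whose generalized separatrices lie in $Y$.
\end{thm}

\begin{rem}\label{reduction}
By Lindel\"of's theorem a generalized separatrix $\gamma$ tends to $0$ uniformly in any narrower sector, so the notion
depends only on the germ of $X$. If $\gamma(s_0)=0$, then $s\mapsto\gamma(s_0+e^{-s})$ is a generalized separatrix which
omits the origin for large $|s|$. In the proofs we may therefore assume that $\gamma$ omits the origin and tends to it
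uniformly.
\end{rem}

The surface in Theorem \ref{surface} is a cusp, so its resolution graph is a cycle; the idea of using a cycle to avoid
separatrices goes back to \cite{Camacho}. In both theorems we start from a vector field with a curve of zeros. A
perturbation of high order replaces this curve by formal invariant curves, which we force to diverge, as the central
manifold of a generic saddle-node does \cite{MR}. Proposition \ref{slow} shows that a leaf cannot approach the origin
quickly along such a curve. It is in the spirit of the relation between Gevrey estimates and exponentially small
differences of solutions \cite{RS}, but we prove it directly. Our vector fields are convergent power series, and we do not
know whether they can be taken polynomial.

\section{Divergent solutions}

Throughout, $c$ and $C$ denote positive constants whose values may change. Consider the equation
\begin{equation}\label{E}
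z=P(u,z)\,\dot z+Q(u,z),\qquad \dot z=u\frac{dz}{du},
\end{equation}
where the matrix $P$ and the vector $Q$ are holomorphic at the origin of $\C\times\C^l$ and vanish on $\{u=0\}$. The
coefficient of $u^k$ on the right involves only coefficients of $z$ of lower order. So \eqref{E} has a unique formal
solution $\hat z=\sum_{k\ge1}a_ku^k$, and the same uniqueness holds modulo any power of $u$.

We call $\hat z$ \emph{strongly divergent} if there are $c_0>0$ and an increasing sequence of integers $k_i$, with
$k_{i+1}/k_i$ bounded, such that $|a_{k_i}|\ge k_i^{c_0k_i}$. A \emph{parametrized solution} on a domain
$\Omega\subset\C$ is a holomorphic map $(w,z):\Omega\to\C\times\C^l$ such that
\[
|z|\le|e^w|,\qquad w'z=P(e^w,z)\,z'+w'\,Q(e^w,z).
\]

\begin{prop}\label{slow}
If $\hat z$ is strongly divergent, there is a constant $K$ with the following property. For every domain $\Omega$, every
sequence $(w_j,z_j)$ of parametrized solutions on $\Omega$ with $\re w_j\to-\infty$ uniformly, and all
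$\sigma_0,\sigma_1\in\Omega$,
\[
\limsup_{j\to\infty}\frac{\re w_j(\sigma_1)}{\re w_j(\sigma_0)}\le K.
\]
\end{prop}

The point is that $K$ does not depend on $\Omega$, $\sigma_0$ or $\sigma_1$.

\subsection{Proof of Proposition \ref{slow}}

Let $K=\max(1,2/c_0)$ and suppose the conclusion fails. Put $R=R_j=-\re w_j(\sigma_0)$. After adding multiples of $2\pi i$
to $w_j$ and passing to a subsequence, $-w_j/R_j$ converges locally uniformly to a holomorphic function $\varphi$ with
$\re\varphi>0$ and $\re\varphi(\sigma_1)>K\re\varphi(\sigma_0)$. In particular $\varphi$ is not constant. After moving
$\sigma_0$ and $\sigma_1$ slightly, we find a domain $\Omega_0\Subset\{\varphi'\ne0\}$ containing both points. Fix numbers
\[
\alpha=\re\varphi(\sigma_0),\qquad K\alpha<\beta_0<\beta<\re\varphi(\sigma_1),
\]
and let $k_*$ be the integer part of $e^{\beta_0R}$. A quantity will be called \emph{negligible} if it is bounded by
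$C\exp(-ce^{\beta R})$. It remains negligible after multiplication by $\exp(Ck_*R)$. From now on $j$ is large.

\smallskip
\emph{Step 1: $z_j$ is almost single valued in $u$.} The function $w_j$ is injective on a disc of fixed radius around each
$\sigma\in\Omega_0$, and the image contains the disc of radius $cR$ around $w_j(\sigma)$. On the latter we regard $z_j$ as
a function $z(w)$, and we put
\[
\Delta(w)=z(w+2\pi i)-z(w).
\]
Evaluation at $w=w_j(\sigma)$ makes $\Delta$ a holomorphic function on $\Omega_0$, with $|\Delta|\le1$.

Let $\rho=|e^{w_j(\sigma)}|$. On the disc of radius $2$ around $w_j(\sigma)$ the functions $z(w)$ and $z(w+2\pi i)$ solve
the same equation \eqref{E}, and they and their derivatives are $O(\rho)$. Subtraction gives
$|\Delta|\le C\rho(|\Delta|+|\dot\Delta|)$, and so $|\Delta|\le C\rho|\dot\Delta|$. By Cauchy's inequality the supremum of
$|\Delta|$ on a concentric disc is at least halved when the radius decreases by $2C\rho$. Hence $|\Delta|\le e^{-c/\rho}$
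at the center. For $\sigma$ in a fixed neighborhood of $\sigma_1$ we have $\rho\le e^{-\beta R}$, so $\Delta$ is negligible
there. By the two constants theorem, $\Delta$ is negligible on every compact subset of $\Omega_0$.

\smallskip
\emph{Step 2: Fourier coefficients.} For $0\le k\le k_*$ define
\[
A_k(\sigma)=\frac1{2\pi i}\int_{w_j(\sigma)}^{w_j(\sigma)+2\pi i}z(w)e^{-kw}\,dw .
\]
Then $2\pi i\,dA_k=\Delta\,e^{-kw_j}dw_j$. Integrating along a fixed path we see that $A_k(\sigma_1)-A_k(\sigma_0)$ is
negligible, uniformly in $k$. Since $|A_k(\sigma_0)|\le e^{2\alpha Rk}$, we get
\begin{equation}\label{fourier}
|A_k(\sigma_1)|\le 2e^{2\alpha Rk}.
\end{equation}

\smallskip
\emph{Step 3: approximation by a power series.} Now let $w_*=w_j(\sigma_1)$ and $\rho=|e^{w_*}|\le e^{-\beta R}$. Take a
smooth function $\psi$ equal to $0$ on $(-\infty,2]$ and to $1$ on $[4,\infty)$. On the rectangle $|\re(w-w_*)|<3$,
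$-1<\im(w-w_*)<2\pi+1$, the function
\[
z(w)-\psi(\im(w-w_*))\,\Delta(w-2\pi i)
\]
has period $2\pi i$. It thus defines a smooth function of $u/\rho$ on a fixed annulus, with negligible $\bar\partial$.
Correcting it by a Cauchy transform, we obtain a Laurent series $\xi(u)$ such that $\xi(e^w)-z(w)$ is negligible on the
rectangle.

Write $\|f\|_r=\sum|f_k|r^k$ for the submultiplicative norm of a Laurent series, and
$\mathcal E(f)=P(u,f)\dot f+Q(u,f)$. By Cauchy's inequalities, for $\rho/e\le r\le\rho$ the norms $\|\xi\|_r$ and
$\|\dot\xi\|_r$ are $O(\rho)$, and $\|\xi-\mathcal E(\xi)\|_r$ is at most a negligible number $\eta$. Split
$\xi=\xi_++\xi_-$, where $\xi_-$ collects the negative powers. We have
\begin{equation}\label{lip}
\|\mathcal E(\xi)-\mathcal E(\xi_+)\|_r\le C\rho\,(\|\xi_-\|_r+\|\dot\xi_-\|_r),
\end{equation}
and $\mathcal E(\xi_+)$ contains no negative powers. Therefore $\|\xi_-\|_r\le C\rho\|\dot\xi_-\|_r+2\eta$. The function
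$g(x)=\|\xi_-\|_{e^x}$ satisfies $g'(x)=-\|\dot\xi_-\|_{e^x}$, so $(g-2\eta)e^{x/(C\rho)}$ is nonincreasing on
$[\log\rho-1,\log\rho]$. It follows that $g(\log\rho-\frac12)$ is negligible, and hence so are $\|\xi_-\|_\rho$ and
$\|\dot\xi_-\|_\rho$. By \eqref{lip}, $\|\xi_+-\mathcal E(\xi_+)\|_\rho$ is negligible.

\smallskip
\emph{Step 4: comparison with $\hat z$.} Consider power series modulo $u^{k_*+1}$, with the norm $\|\cdot\|_\rho$. Here
$\|\dot f\|_\rho\le k_*\|f\|_\rho$, and $\rho k_*\to0$. Thus $\mathcal E$ maps a small ball of fixed radius into itself,
with Lipschitz constant at most $\frac12$. Its fixed point is the truncation of $\hat z$. By Step 3 the truncation of
$\xi_+$ is at a negligible distance from this point. Since $\rho^{-k_*}\le\exp(Ck_*R)$, for $0\le k\le k_*$ the $k$-th
coefficient of $\xi$ differs negligibly both from $a_k$ and from $A_k(\sigma_1)$. So \eqref{fourier} gives
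\[
|a_k|\le3e^{2\alpha Rk},\qquad 0\le k\le k_*.
\]
Some $k_i$ lies between $ck_*$ and $k_*$. For this index the last inequality reads
$c_0\beta_0R\le2\alpha R+O(1)$. This contradicts $\beta_0>K\alpha$. \qed

\section{Curves of zeros}

In this section $V$ is either $(\C^n,0)$, $n\ge2$, or a normal surface $\{h=0\}\subset(\C^3,0)$. Let $X_0\in\Theta_V$
vanish at the origin, and let $\Sigma$ be its zero set. We say that $X_0$ has \emph{simple zeros} if $\dim\Sigma\le1$ and,
at each point of $\Sigma\setminus\{0\}$ near the origin, $0$ is a simple root of the characteristic polynomial of the linear
part of $X_0$.

\begin{prop}\label{zeros}
Suppose that $X_0$ has simple zeros and that $f\in\mathcal O_V$ has no zero on $\Sigma\setminus\{0\}$. For every large $N$
there are $W\in f\,\mm^N\Theta_V$ and $K>0$ such that:
\begin{enumerate}
\item $X=X_0+W$ has an isolated zero at the origin.
\item Let $\Omega$ be a simply connected domain and let $\gamma_j:\Omega\to V\setminus\{0\}$ be holomorphic maps tangent to
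$X$, tending uniformly to $0$. If $|X_0(\gamma_j)|\le C|\gamma_j|^N$ on $\Omega$, with $C$ independent of $j$, then for all
$\sigma_0,\sigma_1\in\Omega$
\[
\limsup_{j\to\infty}\frac{\log|\gamma_j(\sigma_1)|}{\log|\gamma_j(\sigma_0)|}\le K.
\]
\end{enumerate}
\end{prop}

We prepare the proof with a choice of coordinates along each branch of $\Sigma$. After a linear change we may assume that
$\{x_1=0\}$ contains none of the tangent lines of $\Sigma$ at the origin. Let $l=\dim V-1$.

\begin{lem}\label{chart}
For each branch of $\Sigma$ there are a holomorphic germ $\chi:(\C\times\C^l,0)\to(V,0)$, integers $d,d'\ge1$ and
$\kappa$, and a vector field $E\in f\Theta_V$, with the following properties.
\begin{enumerate}
\item The curve $\beta(u)=\chi(u,0)$ covers the branch, $x_1\circ\chi=u^d$, and $\chi$ is a local biholomorphism for
$u\ne0$. For every $Z\in\Theta_V$ we have $\chi^*Z=a_Z\,u\partial_u+b_Z\cdot\partial_y$, where $a_Z$ and $b_Z$ are
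meromorphic with poles only on $\{u=0\}$.
\item If $u\neq0$ is small and $x\in V$ satisfies $x_1=u^d$ and $|x-\beta(u)|\le|u|^{d'+1}$, then $x=\chi(u,y)$, where $y$
is holomorphic in $(u,x)$ and $|y|\le|u|^{-d'}|x-\beta(u)|$.
\item The matrix $A(u)=\partial_yb_{X_0}(u,0)$ is invertible for $u\ne0$, and $M(u)=u^\kappa A(u)^{-1}$ is holomorphic at
$0$.
\item The leading coefficient $v_0$ of $b_E(u,0)$ satisfies $M(0)^jv_0\ne0$ for all $j\ge0$.
\end{enumerate}
\end{lem}

\begin{proof}
Start with an injective parametrization $\beta(u)=(u^d,\beta_2(u),\dots)$ of the branch. If $V=\C^n$, put
$\chi(u,y)=\beta(u)+(0,y)$. If $V$ is a surface, one of $\partial h/\partial x_2$ and $\partial h/\partial x_3$, say the
second, has finite order $k$ along $\beta$. The equation
\[
u^{-2k-1}\,h\big(u^d,\ \beta_2+u^{2k+1}y,\ \beta_3+u^{k+1}y^*\big)=0
\]
is holomorphic and can be solved for $y^*=y^*(u,y)$ by the implicit function theorem. This defines $\chi$. In both cases
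(1) and (2) hold. Since $X_0$ vanishes on $\{y=0\}$, its linear part there is block triangular with diagonal blocks $0$ and
$A$. So $A$ is invertible for $u\ne0$.

Let $\mathbb K$ be the field of meromorphic germs in this variable $u$. It is the fraction field of the local ring of the
branch. The module $f\Theta_V$ spans the tangent spaces of $V$ along $\Sigma\setminus\{0\}$. Hence every line of
$\mathbb K^l$ contains a nonzero vector of the form $b_E(u,0)$ with $E\in f\Theta_V$.

Replace $u$ by a power of a new variable, again called $u$, so that the eigenvalues of $A$ have integer orders. Let
$\kappa$ be the largest of these orders. The characteristic polynomial of $M=u^\kappa A^{-1}$ has holomorphic
coefficients, so $M$ preserves the lattice $\sum_{i<l}M^i\C\{u\}^l$. Multiply this lattice by a power of $u$ so that it has
a basis $G(u)$ with holomorphic entries, and replace $y$ by $G(u)y$. This change preserves (1) and (2), conjugates $A$ by
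$G$, and multiplies $b_E(u,0)$ by $G^{-1}$. Now (3) holds.

The order of $M^jv$ is a nondecreasing function of $j$ for every vector $v$. As $M$ has an eigenvalue of order zero, it is
bounded for some $v\ne0$ in the image of $\mathbb K^l$. Replacing $v$ by $A^{-j_0}v$ with $j_0$ large, we make it
constant. Any $E$ for which $b_E(u,0)$ is a nonzero scalar multiple of $v$ satisfies (4).
\end{proof}

\subsection{Proof of Proposition \ref{zeros}}

\emph{Step 1: an isolated zero.} Let $W_0$ be a generic linear combination of a finite set of generators of
$f\mm^N\Theta_V$. These generators span the tangent space at the points of $V\setminus\{0\}$ where $f\ne0$. By Sard's
theorem the zeros of $X_0+W_0$ there are isolated. At the other points of $V\setminus\{0\}$ we have $X_0+W_0=X_0\ne0$.
Thus $X_0+W_0$ has an isolated zero at the origin. By Nakayama's lemma this persists under perturbations of high order. If
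$\Sigma=\{0\}$ we are done, since by \L ojasiewicz's inequality no sequence as in (2) exists when $N$ is large.

\smallskip
\emph{Step 2: the equation along a branch.} Fix a branch and the data of Lemma \ref{chart}. Choose $q$ so that
$u^qA^{-1}a_Z$ and $u^qA^{-1}b_Z$ are holomorphic for all $Z\in\Theta_V$. Fix an integer $L>q$ such that $L-q$ exceeds the
order of $A^{-1}b_E(u,0)$, and suppose $N>L+q$. Let $X\in X_0+\mm^N\Theta_V$. A curve $y=y(u)$ is tangent to $\chi^*X$ if
and only if $b_X=a_X\dot y$. With $y=u^Lz$ this becomes
\begin{equation}\label{horn}
z=a_XA^{-1}(\dot z+Lz)-u^{-L}A^{-1}(b_X-Ay).
\end{equation}
Now $a_{X_0}$ vanishes on $\{y=0\}$, the function $b_{X_0}-Ay$ vanishes there to second order, and elements of $\mm^N$ pull
back to multiples of $u^N$. So \eqref{horn} is of the form \eqref{E}, with $P=a_XA^{-1}$. Let $\hat z$ be its formal
solution.

If $X$ has an isolated zero, then $a_X(u,u^L\hat z)\ne0$. Otherwise $b_X$ would vanish on the formal curve
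$\chi(u,u^L\hat z)$ too, and so would $X$; but a power of $x_1$ lies in the ideal of the components of $X$. Hence
\begin{equation}\label{leading}
P(u,\hat z)=u^p\big(B_0+O(u)\big),
\end{equation}
where $p\ge1$ and $B_0$ is a nonzero multiple of $M(0)$. Perturbations of $X$ of high order change neither $p$ nor $B_0$.

\smallskip
\emph{Step 3: one large coefficient.} Let $X$ be $X_0+W_0$ or a perturbation of it of high order. Replace $X$ by
$X+x_1^mE$, with $m$ large, and put $\mu=dm$. Then $\hat z$ changes by a series $\delta=O(u^{\mu-L-q})$. Linearizing
\eqref{horn} we find
\[
\delta\equiv P(u,\hat z)\dot\delta+S\delta+u^{\mu-L}A^{-1}(a_E\dot y-b_E)\pmod{u^{2(\mu-L-q)}},
\]
where $S=O(u)$ is a formal matrix independent of $m$, and the last term is evaluated on $y=u^L\hat z$. Multiply by
$(I-S)^{-1}$. By \eqref{leading} and the choice of $L$ we obtain
\[
\delta\equiv B\dot\delta+u^\mu v,\qquad B=u^p\big(B_0+O(u)\big),\qquad v=u^{k_0}\big(v_1+O(u)\big).
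\]
Here $B$ and $v$ do not depend on $m$, the integer $k_0$ is fixed, and $v_1=-M(0)v_0$. Writing $D=u\,d/du$, we have
\[
\delta\equiv u^\mu\sum_{i\ge0}\big(B(D+\mu)\big)^iv\pmod{u^{2(\mu-L-q)}}.
\]
The coefficient of $u^{k_0+pj}$ in the sum receives no contribution from the terms with $i>j$. It is therefore a
polynomial in $\mu$ of degree $j$ with leading coefficient $B_0^jv_1$. By Lemma \ref{chart}(4) we have
$|B_0^jv_1|\ge c^j$. Taking the $j$-th finite difference, we see that the value of this polynomial at $\mu=dm$ has norm at
least $j!\,(c/2)^j$ for some integer $m\in[2pj,2pj+j]$. For large $j$ the order $k=dm+k_0+pj$ is less than $2(dm-L-q)$.

We conclude the following. For every large $j$ there are integers $m\ge2j$ and $k\in[j,C_1j]$ such that, for one of the two
fields $X$ and $X+x_1^mE$, the $k$-th coefficient of the formal solution has norm at least $k^{c_0k}$. The constants
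$c_0$ and $C_1$, and the threshold for $j$, depend only on $X_0+W_0$ and on the data chosen for the branch.

\smallskip
\emph{Step 4: strong divergence.} Starting from $X_0+W_0$, apply Step 3 successively with $j=C_2^i$, $i\ge i_0$, visiting
the branches in cyclic order and keeping each time the field with the large coefficient. Adding $x_1^mE$ changes the formal
solution along any branch only from order $m-C$ on. So if the integers $C_2$ and $i_0$ are large, no step alters the
coefficients secured by the earlier ones, and all the perturbations have high order. The exponents $m$ are distinct and
only finitely many fields $E$ occur. Hence the sum of the perturbations converges near the origin. We obtain $X=X_0+W$,
with $W\in f\mm^N\Theta_V$, which has an isolated zero and whose formal solution along every branch is strongly divergent.

\smallskip
\emph{Step 5: proof of (2).} Fix a large integer $N_0$, depending only on $\Sigma$ and on the numbers $d'$ and $L$ of its
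branches. Distinct points of $\Sigma$ with the same small coordinate $x_1$ are then at distance more than $2|x_1|^{N_0}$.
By \L ojasiewicz's inequality, $|X_0(x)|$ is bounded below by a power of $\operatorname{dist}(x,\Sigma)$. Moreover each
branch is locally a Lipschitz graph over $x_1$, with a uniform constant. Therefore, if $N$ is large, every
$x\in V\setminus\{0\}$ close to $0$ with $|X_0(x)|\le C|x|^N$ has $|x|\le C|x_1|$, and lies within distance $|x_1|^{N_0}$
of a unique point of $\Sigma$ with the same first coordinate.

Apply this to $x=\gamma_j(\sigma)$. Since $\Omega$ is simply connected, the corresponding point of $\Sigma$ can be written
as $\beta(e^{w_j(\sigma)})$, with $w_j$ holomorphic on $\Omega$. After passing to a subsequence the branch does not depend
on $j$. By Lemma \ref{chart}(2),
\[
\gamma_j=\chi(e^{w_j},e^{Lw_j}z_j),\qquad |z_j|\le|e^{w_j}|.
\]
Tangency to $X$ means that $(w_j,z_j)$ is a parametrized solution of \eqref{horn}. As
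$\log|\gamma_j|=d\re w_j+O(1)$, Proposition \ref{slow} gives (2). \qed

\section{Proof of Theorems \ref{main}, \ref{surface} and \ref{extension}}

The decay required in Definition \ref{def} will be used only through the next observation.

\begin{lem}\label{scales}
Suppose that $\Phi(r)\ge cr^\delta$ for large $r$, where $\delta>0$. For every $K_1>1$ there are $\lambda>1$ and a sequence
$r_j\to\infty$ such that $\Phi(\lambda r_j)\ge K_1\Phi(r_j)$.
\end{lem}

\begin{proof}
Choose $\lambda$ with $\lambda^\delta>K_1$. If there were no such sequence, we would have
$c\lambda^{i\delta}r^\delta\le\Phi(\lambda^ir)\le K_1^i\Phi(r)$ for some large $r$ and all $i$, which is absurd.
\end{proof}

\subsection{The cusp}

Let $Y$ be the surface of Theorem \ref{surface}. It is normal, and it is known to be a cusp singularity in the sense of
Hirzebruch \cite{Hirzebruch}; see \cite{Karras}. This means the following. There are a lattice $\Lambda$ in a real
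quadratic field, placed in $\mathbb R^2$ by the two real embeddings, and a totally positive unit $\varepsilon>1$ with
$\varepsilon\Lambda=\Lambda$. Let $\Gamma$ be the group generated by the translations in $\Lambda$ and by
$(\tau_1,\tau_2)\mapsto(\varepsilon\tau_1,\varepsilon^{-1}\tau_2)$. It acts freely and properly on the product of two
upper half-planes. Put
\[
t=(t_1,t_2)=\im\tau,\qquad H(\tau)=\sqrt{t_1t_2}.
\]
Then the quotients $\{H>c\}/\Gamma$, for large $c$, form a basis of punctured neighborhoods of $0$ in $Y$.

We write $x=x(\tau)\in\C^3$ for the quotient map and $\partial_i=\partial/\partial\tau_i$. By normality, $\Theta_Y$
consists of the $\Gamma$-invariant vector fields $F\partial_1+G\partial_2$ defined for large $H$. The dual lattice
$\Lambda^*$ lies in the same quadratic field. So distinct elements of $\Lambda^*$ have distinct first coordinates, and
$|\nu_1\nu_2|\ge c$ for $\nu\in\Lambda^*\setminus\{0\}$. The first part of the following lemma is the classical principle
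of G\"otzky and Koecher.

\begin{lem}\label{cusp}
\begin{enumerate}
\item Let $\Phi$ be an element of $\mm$, or one of the two components of an element of $\Theta_Y$. Then
$\Phi=\sum b_\nu e^{2\pi i\nu\cdot\tau}$, where the set of $\nu\in\Lambda^*$ with $b_\nu\ne0$ is invariant under
$\varepsilon$ and contained in the open positive quadrant. Moreover $|\Phi|\le Ce^{-cH}$ where $t_1$ and $t_2$ are large.
\item We have $cH\le-\log|x|\le CH$ for large $H$.
\item No analytic curve through $0$ in $Y$ is tangent to $\partial_1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We have $\Phi(\varepsilon\tau_1,\varepsilon^{-1}\tau_2)=\varepsilon^k\Phi(\tau)$, with $k=0$ for functions and
$k=\pm1$ for components of vector fields. So the Fourier coefficients along an orbit of $\varepsilon$ form a geometric
progression. If $\nu$ has a negative coordinate, then $e^{-2\pi\nu\cdot t}$ grows doubly exponentially along its orbit,
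and absolute convergence forces $b_\nu=0$. For positive $\nu$ we have $\nu\cdot t\ge2\sqrt{\nu_1\nu_2}\,H\ge cH$. Hence
\[
|\Phi-b_0|\le e^{-cH}\sum_{\nu\ne0}|b_\nu|e^{-\pi\nu\cdot t}\le Ce^{-cH}
\]
where $t_1$ and $t_2$ are large. Finally $b_0=0$, because either $k\ne0$ or $\Phi$ tends to $0$.

(2) By invariance we may assume $1\le t_1/t_2\le\varepsilon^2$. The first inequality follows from (1). For positive
$\nu\in\Lambda^*$, the series
\[
\Phi_\nu=\sum_{k\in\mathbb Z}\exp\big(2\pi i(\varepsilon^k\nu_1\tau_1+\varepsilon^{-k}\nu_2\tau_2)\big)
\]
defines an element of $\mm$. Given a ray in the $t$-plane, choose $\nu$ so that $\nu_1t_1/(\nu_2t_2)$ is close to $1$ on
it. In a cone around this ray the term $k=0$ dominates as $H\to\infty$, so
$C|x|\ge|\Phi_\nu|\ge\frac12e^{-2\pi\nu\cdot t}$. Finitely many of these cones suffice.

(3) Parametrize such a curve by a punctured disc. Its monodromy is an element of $\Gamma$ which fixes the constant value
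of $\tau_2$. A real affine map fixing a point of the upper half-plane is the identity, so the monodromy is trivial. Then
the punctured disc lifts to the product of half-planes, and the lift extends over the puncture. So $H$ is bounded near the
puncture, and the curve does not tend to the origin.
\end{proof}

\subsection{Proof of Theorem \ref{surface}}

For every $g\in\mathcal O_Y$ the vector field $(\partial_2g)\,\partial_1$ is $\Gamma$-invariant. Let $f_1,\dots,f_r$
generate $\mm^kJ$, and put
\[
X_0=F\partial_1,\qquad F=\sum_{i,j}c_{ij}\,f_i\,\partial_2x_j .
\]
The functions $f_i\,\partial_2x_j$ have no common zero, because $x(\tau)$ is an immersion. So for generic constants
$c_{ij}$, zero is a regular value of $F$. On $\{F=0\}$ the eigenvalues of $X_0$ are $0$ and $\partial_1F$. By Lemma
\ref{cusp}(3), $\partial_1F$ does not vanish identically on any branch of this curve. Thus $X_0$ has simple zeros.

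Apply Proposition \ref{zeros} with $f=1$ and a large $N$. We obtain a constant $K$ and a vector field
\[
X=(F+F_1)\partial_1+G\partial_2\in\mm^kJ\,\Theta_Y
\]
with an isolated zero. By Lemma \ref{cusp}(1),
\begin{equation}\label{small}
|F_1|+|G|\le C|x|^N\qquad\text{where $t_1$ and $t_2$ are large.}
\end{equation}

Let $b_\nu$ be the Fourier coefficients of $F$, and set $\mu(t)=\min\{\nu\cdot t:b_\nu\ne0\}$. This function is piecewise
linear on the open quadrant and invariant under $t\mapsto(\varepsilon t_1,\varepsilon^{-1}t_2)$. Hence $\mu\le CH$, and
$\mu$ is not linear. So there is a ray on which the minimum is attained by at least two $\nu$. We call such a ray a
\emph{wall}. By invariance, every interval of values of $t_1/t_2$ whose endpoints have ratio greater than $\varepsilon^2$
contains a wall in its interior. By \eqref{small} and Lemma \ref{cusp}(2), we may take $N$ so large that
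\begin{equation}\label{smaller}
e^{2\pi\mu(t)}F_1\to0\qquad\text{as }t_1,t_2\to\infty.
\end{equation}

Suppose that $X$ has a generalized separatrix $\gamma$, normalized as in Remark \ref{reduction}, and lift it to a map
$\tau(s)$. By Lemma \ref{cusp}(2) we have $H(\tau(r))\ge cr^\delta$. Fix a large $K_1$, and take $\lambda$ and $r_j$ from
Lemma \ref{scales}, applied to $H(\tau(r))$. Put $R_j=H(\tau(r_j))$ and $\gamma_j(\sigma)=\gamma(r_j\sigma)$. Choose a lift
$\tau^j$ of $\gamma_j$ for which $\re\tau^j(1)$ is bounded and $1\le t_1/t_2\le\varepsilon^2$ at $\sigma=1$. Along a
subsequence $\tau^j/R_j$ converges, locally uniformly on the sector $\{|\arg\sigma|<\theta\}$, to a holomorphic map
$T=(T_1,T_2)$ into the product of half-planes. It satisfies
\begin{equation}\label{growth}
H(T(\lambda))\ge K_1H(T(1)).
\end{equation}
There are two cases.

\smallskip
\emph{Case 1: $T_2$ is not constant.} Choose a simply connected domain $\Omega\Subset\{T_2'\ne0\}$ containing points
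$\sigma_0$ near $1$ and $\sigma_1$ near $\lambda$ with $H(T(\sigma_1))\ge\frac12K_1H(T(\sigma_0))$. On $\Omega$ the ratio
$(\tau_1^j)'/(\tau_2^j)'$ is bounded, and tangency to $X$ gives $(F+F_1)(\tau^j_2)'=G\,(\tau_1^j)'$. By \eqref{small} we get
$|F|\le C|x|^N$ along $\tau^j$. Since $\partial_1x$ is bounded by Cauchy's inequality,
$|X_0(\gamma_j)|\le C|\gamma_j|^N$ on $\Omega$. Proposition \ref{zeros}(2) and Lemma \ref{cusp}(2) now give $K_1\le CK$,
with $C$ depending only on $Y$. This is false for large $K_1$.

\smallskip
\emph{Case 2: $T_2$ is constant.} By \eqref{growth}, $\im T_1$ is a nonconstant harmonic function which varies by a factor
of at least $K_1^2>\varepsilon^2$. Hence $\im T$ lies on a wall along a nonempty level set of $\im T_1$. This set is not
discrete, so it contains a point $\sigma_*$ with $T_1'(\sigma_*)\ne0$. There are points $\sigma_j\to\sigma_*$ such that
$p_j=\tau^j(\sigma_j)$ has its imaginary part on that wall. Near $\sigma_j$ the image of $\tau^j$ is a graph
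\[
\zeta\mapsto p_j+(\zeta,g_j(\zeta)),\qquad|\zeta|<cR_j,
\]
with $g_j(0)=0$ and $g_j'\to0$ uniformly. The field $X$ is tangent to this graph and does not vanish on it. Therefore its
first component $F+F_1$ has no zero on the graph.

Now multiply $F+F_1$ by $e^{2\pi\mu(\im p_j)}$ and let $j\to\infty$. The term $F_1$ tends to zero by \eqref{smaller}, since
$\mu$ changes by a bounded amount when $\zeta$ is bounded. The Fourier modes of $F$ which are not minimal on the wall
satisfy $\nu\cdot t-\mu(t)\ge c\,\nu\cdot t$ there, so their sum tends to zero too. Along a subsequence we obtain, locally
uniformly in $\zeta\in\C$, a limit
\[
\sum_\nu b_\nu\,\omega_\nu\,e^{2\pi i\nu_1\zeta},\qquad|\omega_\nu|=1,
\]
where $\nu$ runs over the finite set of minimal modes. There are at least two of them, and their frequencies $\nu_1$ are
distinct. By Hurwitz's theorem this exponential sum has no zeros. But an entire function of exponential type without zeros
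is a single exponential. This contradiction completes the proof. \qed

\subsection{Proof of Theorem \ref{extension}}

We first extend $Z$ to a field having $h$ as a first integral. By hypothesis, $Z$ is a sum of restrictions of fields
$\phi\,E(h)\,U$, where $\phi\in\mm^k$, the field $E$ is constant, and $U$ is a field on $\C^n$ tangent to $Y$. The field
$\phi\,(E(h)U-U(h)E)$ has the same restriction to $Y$ and annihilates $h$. Let $\tilde Z$ be the sum of these fields.

Let $U_1,\dots,U_r$ be the products of the monomials of degree $k$ with the fields
$h_{x_a}\partial_{x_b}-h_{x_b}\partial_{x_a}$. They span the bundle $\ker dh$ outside the origin. Put
\[
X_0=\tilde Z+h\sum c_iU_i .
\]
This field has no zero on $Y\setminus\{0\}$. For generic constants $c_i$ it is transverse to the zero section of
$\ker dh$ outside $Y$, by Sard's theorem. So its zero set $\Sigma$ has dimension at most one and meets $Y$ only at the
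origin. At a point of $\Sigma\setminus\{0\}$ the linear part of $X_0$ has image $\ker dh$ and kernel $T\Sigma$. These
subspaces are transverse near the origin, because $h$ is nonconstant on each branch of $\Sigma$. Thus $X_0$ has simple
zeros. By \L ojasiewicz's inequality there is $a\ge1$ such that
\begin{equation}\label{loj}
|h(x)|+|X_0(x)|\ge|x|^a\qquad\text{near }0.
\end{equation}

Apply Proposition \ref{zeros} with $f=h$ and a large $N>\max(a,k)$. We obtain a constant $K$ and a field $X=X_0+W$ which
extends $Z$ and has an isolated zero of order at least $k$. Moreover
\[
X(h)=g\,h,\qquad g\in\mm^N .
\]

Suppose that a generalized separatrix $\gamma$, normalized as in Remark \ref{reduction}, is not contained in $Y$. Since $Y$
is invariant, $h\circ\gamma$ has no zeros. So $-\log h(\gamma(s))$ is holomorphic with positive real part. Fix a large
$K_1$, and take $\lambda$ and $r_j$ from Lemma \ref{scales}, applied to $-\log|h(\gamma(r))|$. Put
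$\gamma_j(\sigma)=\gamma(r_j\sigma)$ and $R_j=-\log|h(\gamma_j(1))|$. For suitable determinations of the logarithm, and
along a subsequence, $-\log(h\circ\gamma_j)/R_j$ converges to a holomorphic function $\varphi$ with
$\re\varphi(\lambda)\ge K_1\re\varphi(1)>0$.

Choose a simply connected domain $\Omega\Subset\{\varphi'\ne0\}$ containing points $\sigma_0$ and $\sigma_1$ with
$\re\varphi(\sigma_1)\ge\frac12K_1\re\varphi(\sigma_0)$. Since $\gamma_j'$ is proportional to $X(\gamma_j)$,
\[
|X(\gamma_j)|\cdot\big|(\log h\circ\gamma_j)'\big|=|\gamma_j'|\cdot|g(\gamma_j)| .
\]
On $\Omega$ the second factor on the left is at least $cR_j$, and $\gamma_j'$ is bounded. Hence
$|X(\gamma_j)|\le C|\gamma_j|^N$, and so also $|X_0(\gamma_j)|\le C|\gamma_j|^N$. Then \eqref{loj} gives
\[
\tfrac12|\gamma_j|^a\le|h(\gamma_j)|\le C|\gamma_j|\qquad\text{on }\Omega .
\]
Together with Proposition \ref{zeros}(2), this yields $K_1\le2aK$, which is false for large $K_1$. \qed

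\subsection{Proof of Theorem \ref{main}}

For $n=3$, extend the vector field of Theorem \ref{surface} by means of Theorem \ref{extension}. A generalized separatrix
of the extension would lie in $Y$, where there is none. To pass from $\C^{n-1}$ to $\C^n$, apply Theorem \ref{extension}
with $h=x_n$, for which $J$ is the unit ideal. \qed

\section{Series solutions and blow-ups}

We end by translating Theorem \ref{main} into statements about expansions, about complex time, and about the singularities
that can appear after blowing up.

\begin{thm}\label{last}
Let $X$ be a vector field given by Theorem \ref{main}, and let $B$ be a small closed ball centered at the origin.
\begin{enumerate}
\item No nonconstant curve
\[
t\mapsto\Phi\big(t^{\lambda_1}(\log t)^{m_1},\dots,t^{\lambda_r}(\log t)^{m_r}\big),\qquad \re\lambda_i>0,\quad
m_i\in\mathbb Z,
\]
with $\Phi:(\C^r,0)\to(\C^n,0)$ holomorphic, is tangent to $X$.
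\item For any $\theta>0$ and $R>1$, the only solution of $dx/dt=X(x)$ which stays in $B$ on the region
$\{|t|>R,\ |\arg t|<\theta\log|t|\}$ of the Riemann surface of the logarithm is $x=0$.
\item Let $\pi:M\to(\C^n,0)$ be a modification, with $M$ smooth, which is an isomorphism outside $D=\pi^{-1}(0)$. Let $Z$
be a local generator of the lifted foliation which vanishes at a point $p\in D$. Then for every $\omega\in\C^*$ the local
stable manifold of $p$ for the real flow of $\omega Z$ is contained in $D$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) With $t=e^{-s}$ and $s$ in a narrow sector, such a curve would be a generalized separatrix.

(2) The map $\gamma(s)=x(e^s)$ is bounded on a sector, and $\gamma'(s)=e^sX(\gamma(s))$. Cauchy's inequality gives
$|X(\gamma(s))|\le Ce^{-s}$ for large real $s$. The zero of $X$ is isolated, so \L ojasiewicz's inequality gives
$|\gamma(s)|\le Ce^{-cs}$. Hence $\gamma$ is constant and equal to $0$.

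(3) The local stable manifold is the invariant complex submanifold tangent to the sum of the generalized eigenspaces of
$\omega Z$ whose eigenvalues have negative real part. Every trajectory in it extends to a narrow sector of complex time
and tends to $p$ exponentially fast there. If such a trajectory were not contained in $D$, its image under $\pi$ would be
a generalized separatrix of $X$.
\end{proof}

\begin{rem}
By (3), every singular point of the lifted foliation on $D$ with a nonzero eigenvalue has all its strong invariant
manifolds inside the exceptional set. In particular no blow-up produces a singularity in the Poincar\'e domain. The vector
fields of Theorem \ref{main} do have formal invariant curves. Indeed, the limit computed in Case 2 of the proof of Theorem
\ref{surface} shows that $F$ has zeros arbitrarily close to the origin, and each branch of $\{F=0\}$ gives rise to a
divergent invariant curve $\chi(u,u^L\hat z)$.
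\end{rem}

\begin{thebibliography}{99}

\bibitem{Brunella} Brunella, M.: \emph{Instability of equilibria in dimension three}. Ann. Inst. Fourier 48 (1998),
1345--1357.

\bibitem{Camacho} Camacho, C.: \emph{Quadratic forms and holomorphic foliations on singular surfaces}. Math. Ann. 282
(1988), 177--184.

\bibitem{CS} Camacho, C., Sad, P.: \emph{Invariant varieties through singularities of holomorphic vector fields}. Ann. of
Math. (2) 115 (1982), 579--595.

\bibitem{GL} G\'omez-Mont, X., Luengo, I.: \emph{Germs of holomorphic vector fields in $\C^3$ without a separatrix}.
Invent. Math. 109 (1992), 211--219.

\bibitem{Guillot} Guillot, A.: \emph{Vector fields, separatrices and Kato surfaces}. Ann. Inst. Fourier 64 (2014),
1331--1361.

\bibitem{Hirzebruch} Hirzebruch, F.: \emph{Hilbert modular surfaces}. Enseign. Math. (2) 19 (1973), 183--281.

\bibitem{Karras} Karras, U.: \emph{Deformations of cusp singularities}. Several complex variables, Proc. Sympos. Pure Math.
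30, Part 1, Amer. Math. Soc. (1977), 37--44.

\bibitem{KF} Kozlov, V. V., Furta, S. D.: \emph{Asymptotic solutions of strongly nonlinear systems of differential
equations}. Springer Monographs in Mathematics (2013).

\bibitem{LO} Luengo, I., Olivares, J.: \emph{Germs of holomorphic vector fields in $\C^m$ without a separatrix}. Trans.
Amer. Math. Soc. 352 (2000), 5511--5524.

\bibitem{MR} Martinet, J., Ramis, J.-P.: \emph{Probl\`emes de modules pour des \'equations diff\'erentielles non
lin\'eaires du premier ordre}. Publ. Math. Inst. Hautes \'Etudes Sci. 55 (1982), 63--164.

\bibitem{RS} Ramis, J.-P., Sibuya, Y.: \emph{Hukuhara domains and fundamental existence and uniqueness theorems for
asymptotic solutions of Gevrey type}. Asymptotic Anal. 2 (1989), 39--94.

\bibitem{Rebelo} Rebelo, J. C.: \emph{Singularit\'es des flots holomorphes}. Ann. Inst. Fourier 46 (1996), 411--428.

\bibitem{RR} Rebelo, J. C., Reis, H.: \emph{Global dynamics and perspectives on singularities of holomorphic foliations}.
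arXiv:2301.05534.

\end{thebibliography}

\end{document}
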